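# Optimal regularity for Tresca friction in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the three-dimensional Lamé and Stokes systems with the Tresca friction law are $C^{1,1/2}$ up to the friction surface. In particular, the stress is bounded and Hölder continuous, including at the stick–slip transition. The exponent is optimal, and the result holds for every Poisson ratio in $(-1,\frac12)$. The main step extends the phase-separation argument of Allen, Lindgren and Petrosyan to these systems, without a monotonicity formula.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a domain, and let $\Gamma$ be a relatively open $C^\infty$ part of its boundary, with outer normal $n$. Let $U\in H^1(\Omega;\mathbb R^3)$ have stress $\sigma\in L^2(\Omega)$, with $\operatorname{div}\sigma$ smooth up to $\Gamma$. Write $U_T$ and $\sigma_T$ for the tangential parts of $U$ and $\sigma n$. The *Tresca law* with threshold $g$ is
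$$|\sigma_T|\le g,\qquad \sigma_T\cdot U_T=-g|U_T|\qquad\text{a.e. on }\Gamma. \tag{1.1}$$
It arises by adding $\int_\Gamma g|U_T|$ to the energy. We consider three classical models, with constants $\mu>0$ and $3\lambda+2\mu>0$.

* **(A) Bilateral contact.** Here $\sigma=\lambda(\operatorname{div}U)I+\mu(\nabla U+\nabla U^T)$, and $U\cdot n$ is a given smooth function on $\Gamma$.
* **(B) Prescribed normal stress.** Here $\sigma$ is as in (A), and $\sigma n\cdot n$ is a given smooth function on $\Gamma$.
* **(C) Stokes flow with threshold slip.** Here $\sigma=-PI+\mu(\nabla U+\nabla U^T)$, $\operatorname{div}U=0$, and $U\cdot n=0$ on $\Gamma$.

### Previous results

The variational theory is due to Duvaut–Lions [DL] for elasticity and to Fujita [F] for fluids. Difference quotients give $H^2$ regularity; for (C) this is Saito's theorem [Sa]. Knees–Schröder [KS] obtain global fractional Sobolev regularity in nonsmooth configurations. Since $\sigma_T$ is bounded, linear theory gives $\nabla U\in L^q_{\rm loc}$ for all $q<\infty$. To my knowledge, neither continuity nor boundedness of the stress was known for these three-dimensional problems.

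Sharp results were available for three related problems.

* For the *scalar* analogue of (1.1), Allen–Lindgren–Petrosyan [ALP] proved that the positive and negative phases cannot meet. This reduces the problem to the thin obstacle problem, whose solutions are $C^{1,1/2}$ [AC].
* For *frictionless* Signorini contact, Schumann [Sc] proved $C^{1,\alpha}$ regularity and Andersson [An] proved $C^{1,1/2}$. See also Rüland–Shi [RS].
* For the *interior* system $\Delta u=u/|u|$, Du–Tang–Wang [DTW] recently proved the scale-critical $C^{1,1}$ bound. The corresponding bound for (1.1) would be Lipschitz continuity.

### New results

**Theorem 1.** *Let $g>0$ be locally Lipschitz on $\Gamma$. In each of the cases (A), (B), (C), every solution of (1.1) satisfies*
$$U\in C^{1,1/2}_{\rm loc}(\Omega\cup\Gamma),\qquad \sigma\in C^{0,1/2}_{\rm loc}(\Omega\cup\Gamma).$$

The exponent is optimal. For constant $g$ and $\Omega=\{x_3>0\}$, the field
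$$U=\big(0,\ g x_3/\mu+\operatorname{Re}(x_1+ix_3)^{3/2},\ 0\big)$$
solves all three problems near the origin.

Since $U_T/|U_T|=-\sigma_T/g$ wherever $U_T\ne0$, the slip direction extends to a locally $C^{0,1/2}$ field on $\Gamma$. Thus points slipping in opposite directions are locally a definite distance apart. This is the vector form of the separation theorem of [ALP]. We do not treat loss of contact, Coulomb friction, or the smoothness of the stick–slip interface.

Theorem 1 follows from a result in the plane. Fix $\kappa\in[-\frac12,1]$, and let $L$ be the Fourier multiplier on maps $\mathbb R^2\to\mathbb R^2$ with symbol
$$L(\xi)=|\xi|I+\kappa\,\frac{\xi\otimes\xi}{|\xi|}.$$
Let $\mathcal S(M)$ be the set of $u\in W^{1,8}(\mathbb R^2;\mathbb R^2)$ supported in $\overline B_2$ such that
$$Lu+gf=h,\qquad |f|\le1,\qquad f\cdot u=|u| \tag{1.2}$$
in $B_1$, for some $f,g,h$ with $g\ge1/M$ and
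$$\|u\|_{W^{1,8}}+\|g\|_{W^{1,8}(B_1)}+\|h\|_{W^{1,8}(B_1)}\le M.$$

**Theorem 2.** *Every $u\in\mathcal S(M)$ satisfies $\|u\|_{C^{1,1/2}(B_{1/2})}\le C(M,\kappa)$.*

### Method

The key idea comes from the classification of homogeneous solutions in [ALP, §8]. One subtracts an admissible constant flux and tests the equation with the solution. The friction term then has one sign, and a spectral inequality gives the other.

We subtract an *average* of the friction force, which is admissible by convexity. We prove the spectral inequality on all scales at once by the Mellin transform, in the spirit of Kondrat'ev's method and Maz'ya's weighted positivity. For our systems this inequality has one indefinite term. The friction bound controls that term for $-\frac12\le\kappa\le1$ (§2).

It follows that $u$ vanishes faster than linearly at each zero. Near such a point, $|u|$ almost solves a scalar nonlocal obstacle problem. We transfer the estimates of Ros-Oton–Weidner [RW] from that problem to $u$ in §§3–5. The reduction to the boundary in §6 follows the approach of [Sc, RS].

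**Conventions.** For noninteger $\alpha>0$, $C^\alpha$ is the usual Hölder space, and $[\cdot]_{1/2}$ is the $C^{1/2}$ seminorm. We use standard Calderón–Zygmund and Schauder estimates. Away from $0$, the kernel of $L$ is smooth and homogeneous of degree $-3$. For $\chi\in C_c^\infty$, the commutators $[L,\chi]$ and $[[L,\chi],\chi]$ have orders $0$ and $-1$. Since $Lu$ is bounded in $B_1$, every $u\in\mathcal S(M)$ has $\nabla u\in BMO_{\rm loc}(B_1)$.

## 2. There are no first-order zeros

**Proposition 3.** *If $u\in\mathcal S(M)$ vanishes at $x_*\in B_1$, then $u(x)=o(|x-x_*|)$.*

Translate so that $x_*=0$, and identify $\mathbb R^2$ with $\mathbb C$, with variable $z=re^{i\theta}$. Put $\Lambda=(-\Delta)^{1/2}$ and $T=\Lambda\partial_{\bar z}\partial_z^{-1}$. Then
$$Lu=\big(1+\tfrac\kappa2\big)(\Lambda u+\beta T\bar u),\qquad \beta=\frac{\kappa}{2+\kappa}\in\big[-\tfrac13,\tfrac13\big].$$
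Recall that $g,h\in C^{3/4}$. After multiplying $u$ by a positive constant, there is a constant $c\in\mathbb C$ such that
$$F:=-\Lambda u-\beta T\bar u=f+c+O(r^{3/4})\quad\text{near }0. \tag{2.1}$$
Also $F\in L^8(\mathbb R^2)$, and $F=O(r^{-3})$ at infinity.

### Step 1. The symbols

Let $\gamma=a+i\tau$ with $0<a<1$. The classical formula for $\Lambda$ on homogeneous functions is
$$\Lambda(r^\gamma e^{ik\theta})=m_k(\gamma)r^{\gamma-1}e^{ik\theta},\qquad
m_k=2\,\frac{\Gamma(\frac{|k|+2+\gamma}2)\,\Gamma(\frac{|k|+1-\gamma}2)}{\Gamma(\frac{|k|+1+\gamma}2)\,\Gamma(\frac{|k|-\gamma}2)}.$$
In particular $m_2(1)=\frac32$ and $m_3(1)=\frac83$. For all $k\in\mathbb Z$,
$$\frac{m_k}{m_{k-2}}=\frac{(k+\gamma)(k-1-\gamma)}{(k-1+\gamma)(k-2-\gamma)}. \tag{2.2}$$
By scaling and rotation, $T$ maps $r^\gamma e^{i(k-2)\theta}$ to a multiple of $r^{\gamma-1}e^{ik\theta}$. The identity $\partial_zT=\partial_{\bar z}\Lambda$ shows that the multiple is
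$$\frac{\gamma+1-k}{\gamma+k-1}\,m_{k-2}=s_km_k,\qquad s_k:=\frac{\gamma+2-k}{\gamma+k}. \tag{2.3}$$
Note that $s_ks_{2-k}=1$.

We claim that for $k\ge1$,
$$\operatorname{Re}m_k(\gamma)\ge m_k(a)>0,\qquad \tau\operatorname{Im}m_k(\gamma)\le0,\qquad
\operatorname{Re}\frac1{m_k(\gamma)}\ge\frac{(k-a)^2}{m_k(a)\,|k-\gamma|^2}. \tag{2.4}$$

To see this, expand the kernel $1/(2\pi|x-y|)$ of $\Lambda^{-1}$ in Legendre polynomials. We have $P_l(\cos\theta)=\sum_{|j|\le l}p_{lj}e^{ij\theta}$, with $p_{lj}\ge0$ and $p_{lk}=O_k(1/l)$. Radial integration gives
$$\frac1{m_k(\gamma)}=\sum_{l\ge k}\frac{(2l+1)p_{lk}}{\zeta_l(\gamma)},\qquad \zeta_l(\gamma)=(l-\gamma)(l+1+\gamma).$$
This holds first for $-1<a<0$, and then for $-1<a<k$ by analytic continuation.

Now $\zeta_l(\gamma)=\zeta_l(a)+\tau^2-i(1+2a)\tau$, which gives the second assertion in (2.4). It also shows that $1/\zeta_l(\gamma)$ lies in the closed disc with diameter $[0,1/\zeta_l(a)]$. Summing, $1/m_k(\gamma)$ lies in the disc with diameter $[0,1/m_k(a)]$, which is the first assertion. The third follows from
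$$\operatorname{Re}\frac{\zeta_l(a)}{\zeta_l(\gamma)}
=\frac{(l-a)^2}{|l-\gamma|^2}\cdot\frac{1+\tau^2/\zeta_l(a)}{1+\tau^2/(l+1+a)^2}\ge\frac{(k-a)^2}{|k-\gamma|^2}.$$

### Step 2. The transformed equation

Put $t=\log r$ and $v=u/r$. Let $v_k(t)$ and $F_k(t)$ be the Fourier coefficients in $\theta$. The transform
$$\widehat\phi(\gamma)=\int_{\mathbb R}\phi(t)e^{(1-\gamma)t}\,dt$$
is an isometry from $L^2(e^{2(1-a)t}dt)$ to $L^2(d\tau/2\pi)$. Step 1 gives
$$-\widehat{F_k}=m_k\big(\widehat{v_k}+\beta s_k\widehat{\overline{v_{2-k}}}\big). \tag{2.5}$$

Indeed, for $u\in C_c^\infty(\mathbb C\setminus\{0\})$ this follows by Mellin inversion. Our $u$ vanishes at $0$ and belongs to $W^{1,q}$ near $0$ for all $q<\infty$. So $u/r$ and $\nabla u$ belong to $L^2(r^{-2a}dx)$, and $u$ can be approximated in these norms by such test functions. Singular integrals are bounded on this space, since $r^{-2a}$ is an $A_2$ weight. Hence (2.5) passes to the limit.

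The symbols are real for real $\gamma$. Therefore (2.5) also holds with all the functions $F_j,v_j$ replaced by their conjugates.

Fix $k\ge2$, and write $X=\widehat{v_{2-k}}$ and $Y=\widehat{\overline{F_k}}$. Solving the equations for the modes $k$ and $2-k$, and using (2.3), we get
$$-\widehat{\overline{v_k}}=\frac{Y}{m_k}+\beta s_kX,\qquad
-\widehat{F_{2-k}}=(1-\beta^2)m_{k-2}X-\beta\,\frac{\gamma+k-1}{\gamma+1-k}\,Y. \tag{2.6}$$

### Step 3. The spectral inequality

Define the average
$$GF_0(t)=\int_0^\infty e^{-s}F_0(t-s)\,ds.$$
The operator $G$ has symbol $1/\gamma$. Set
$$J(t)=\frac1{2\pi}\operatorname{Re}\int_0^{2\pi}(F-GF_0)\,\bar v\,d\theta,$$
$$Z(t)=4\int_0^\infty\big(e^{-s}-e^{-(2+2a)s}\big)\overline{F_3(t+s)}\,ds.$$
We claim that for all $a<1$ sufficiently close to $1$,
$$\int_{\mathbb R}\Big(J+\tfrac34|v_0|^2+\tfrac1{25}|Z|^2-\tfrac13|Z||v_{-1}|\Big)e^{2(1-a)t}\,dt\le0. \tag{2.7}$$

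Expand $-\int Je^{2(1-a)t}dt$ by Plancherel. The mode $k=1$ contributes a nonnegative amount. Indeed, (2.5) acts on $\operatorname{Re}v_1$ and $\operatorname{Im}v_1$ by the multipliers $(1\pm\beta)m_1$, and $\operatorname{Re}m_1>0$.

The remaining modes form the pairs $\{2-k,k\}$ with $k\ge2$. By (2.6), each pair contributes $\int Q_k\,d\tau/2\pi$, where
$$Q_k=(1-\beta^2)(\operatorname{Re}n_k)|X|^2+\big(\operatorname{Re}m_k^{-1}\big)|Y|^2+\beta\operatorname{Re}(c_kY\bar X).$$
For $k\ge3$, the coefficients are
$$n_k=m_{k-2},\qquad c_k=\overline{s_k}-\frac{\gamma+k-1}{\gamma+1-k}=\frac{(2k-2)(1+2a)}{(k-1-\gamma)(k+\bar\gamma)}.$$
For $k=2$, subtracting $GF_0$ multiplies $\widehat{F_0}$ by $(\gamma-1)/\gamma$. Thus
$$n_2=\frac{\gamma-1}{\gamma}m_0=\frac{1+\gamma}{2+\gamma}m_2,\qquad
c_2=\overline{s_2}-\frac{\gamma+1}{\gamma}=-\frac{2+3a+i\tau}{\gamma(2+\bar\gamma)}.$$

By (2.4), $\operatorname{Re}n_k(\gamma)\ge n_k(a)$. For $k=2$ we also use that $\frac{1+\gamma}{2+\gamma}$ has real part at least $\frac{1+a}{2+a}$, and imaginary part of the sign of $\tau$.

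Since $b/|b+i\tau|$ is nondecreasing in $b>0$, the formulas above give $|c_k(\gamma)|\le|c_k(a)|(k-a)/|k-\gamma|$ for all $k\ge2$. So (2.4) yields
$$\big(\operatorname{Re}m_k^{-1}\big)|Y|^2\ge\frac{|c_kY|^2}{N_k},\qquad N_k:=c_k(a)^2m_k(a). \tag{2.8}$$
Completing the square and using $|\beta|\le\frac13$,
$$Q_k\ge\Big(\tfrac89n_k(a)-\tfrac1{36}N_k\Big)|X|^2.$$
There are three cases.

* **$k\ge4$.** Here $c_k(a)\le\frac{6(k-1)}{k(k-2)}\le\frac94$, and $m_k(a)\le\frac83m_{k-2}(a)$ by (2.2). So $N_k\le\frac{27}2n_k(a)$ and $Q_k\ge0$.
* **$k=2$.** As $a\to1$, we have $n_2(a)\to1$ and $N_2\to\frac{25}6$. Since $\frac89-\frac{25}{216}>\frac34$, we get $Q_2\ge\frac34|\widehat{v_0}|^2$ for $a$ near $1$.
* **$k=3$.** Here $c_3=4\big(\frac1{2-\gamma}-\frac1{3+2a-\gamma}\big)$, so $c_3Y=\widehat Z$. Also $N_3\to24$. For $a$ near $1$, (2.8) gives $Q_3\ge\frac1{25}|\widehat Z|^2+\beta\operatorname{Re}\big(\widehat Z\,\overline{\widehat{v_{-1}}}\big)$.

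Summing and returning to the variable $t$ proves (2.7).

### Step 4. The friction law

Let $\rho(t)$ be the mean of $|v(t,\cdot)|$ over the circle. Then $|v_0|,|v_{-1}|\le\rho$. Choose $t_0<0$ so that (2.1) holds for $t<t_0$. For such $t$ we also have $\rho\le Ce^{-t/4}$.

The constant $c$ cancels from $F-GF_0$. Since $f\cdot v=|v|$ and $|Gf_0|\le1$,
$$J\ge D-Ce^{t/2}\quad(t<t_0),\qquad D:=\rho-|v_0|\ge0.$$

The kernel defining $Z$ is nonnegative and has mass $4\big(1-\frac1{2+2a}\big)\le3$. Since $|f_3|\le1$, it follows that
$$|Z|\le3+Ce^{3t/4}\qquad(t<t_0).$$
Moreover $Z$ is bounded on $\mathbb R$. All these constants are independent of $a$.

Put $y=\min\{1,|Z|/3\}$. For $t<t_0$, the bracket in (2.7) is at least
$$(1-y)D+\tfrac34|v_0|^2+\tfrac9{25}y^2-y|v_0|-Ce^{t/2}.$$
The quadratic form in $(|v_0|,y)$ is positive definite, because $4\cdot\frac34\cdot\frac9{25}>1$. Considering $y\ge\frac12$ and $y<\frac12$ separately, we see that the bracket is at least
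$$c'\min\{1,\rho\}^2-Ce^{t/2},$$
with an absolute constant $c'>0$.

The integral over $t>t_0$ in (2.7) is bounded below independently of $a$, since $v=0$ for large $t$. Letting $a\uparrow1$ gives
$$\int_{-\infty}^{t_0}\min\{1,\rho(t)\}^2\,dt<\infty. \tag{2.9}$$

### Step 5. Conclusion

Suppose that $S_j:=\sup_{B_{r_j}}|u|\ge\varepsilon r_j$ for some $\varepsilon>0$ and $r_j\to0$. Since $\nabla u\in BMO$ near $0$, each $u(r_jx)/r_j$ is a linear map plus a function bounded in $C^{1/2}(\overline B_1)$, uniformly in $j$. The linear map has norm at most $S_j/r_j+C$.

Hence a subsequence of $u(r_j\,\cdot)/S_j$ converges uniformly on $\overline B_1$ to a function of sup norm $1$. On the other hand, the mean of $|u(r_j\,\cdot)|/S_j$ over $\partial B_s$ is at most $\varepsilon^{-1}\rho(\log(r_js))$. By (2.9), this tends to zero in measure on $0<s<1$. So the limit vanishes, a contradiction. ∎

## 3. A perturbed scalar obstacle problem

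For a unit vector $e$, define the scalar operator $Aw=e\cdot L(we)$. Its symbol is $A(\xi)=|\xi|+\kappa(e\cdot\xi)^2/|\xi|$. Differentiating the kernel of $\Lambda^{-1}$ gives
$$Aw(x)=\mathrm{p.v.}\!\int\big(w(x)-w(x+y)\big)\,\frac{1+\kappa\big(3(e\cdot y)^2/|y|^2-1\big)}{2\pi|y|^3}\,dy.$$
This kernel is nonnegative because $-\frac12\le\kappa\le1$. The inverse $A^{-1}$ is convolution with the positive function $1/(2\pi A(x^\perp))$.

For $\varphi\in C_c(\mathbb R^2)$, let $V[\varphi]$ be the solution of the obstacle problem. It is the continuous function $V\ge\varphi$, vanishing at infinity, with $AV\ge0$ in $\mathbb R^2$ and $AV=0$ in $\{V>\varphi\}$. The maximum principle gives
$$\|V[\varphi]-V[\psi]\|_\infty\le\|\varphi-\psi\|_\infty. \tag{3.1}$$

We use the following case of [RW, Theorem 1.3]. It applies to symmetric homogeneous kernels that are nonnegative, bounded on the circle and not identically zero.

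**Theorem (Ros-Oton–Weidner).** *Let $0<\alpha<1$ and $\varphi\in C_c^{2+\alpha}(\mathbb R^2)$, and put $W=V[\varphi]-\varphi$. Then*
$$\|V[\varphi]\|_{C^{3/2}(\mathbb R^2)}\le C\|\varphi\|_{C^{2+\alpha}}. \tag{3.2}$$
*For each $x_1\in\partial\{W>0\}$ there is $b\in\mathbb R^2$ such that, in $B_1(x_1)$,*
$$\big|W(x)-(b\cdot(x-x_1))_+^{3/2}\big|\le C\|\varphi\|_{C^{2+\alpha}}|x-x_1|^{7/4}. \tag{3.3}$$

We need a local version that allows a rough error term.

**Lemma 4.** *Let $w\ge0$ be supported in $\overline B_5$, with $\|w\|_{C^{1/2}}\le1$. Suppose that*
$$Aw=\nu-\ell+q+E\quad\text{in }B_4,$$
*where $\nu\ge0$ is bounded, $\nu w=0$, $\ell\ge0$ is a constant, and $\|q\|_{C^2(B_4)}\le1$. Then there is $W\ge0$ with $|w-W|\le C\|E\|_{L^3(B_4)}$ in $B_1$, such that $\omega(s)=\sup_{B_s}W$ satisfies, for $0<s\le1$,*
$$\omega(s)\le2W(0)+Cs^{3/2}, \tag{3.4}$$
$$\omega(s/2)^{2/3}\le\tfrac12\omega(s)^{2/3}+2W(0)^{2/3}+Cs^{31/30}. \tag{3.5}$$
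*The constant $C$ depends only on $\kappa$.*

*Proof.* Extend $E$ by zero, and put $\delta=\|A^{-1}E\|_\infty\le C\|E\|_{L^3}$.

**Large $\ell$.** Fix a smooth $\psi\ge0$ that equals $0$ in $B_1$ and $1$ outside $B_2$. Suppose that $w-A^{-1}E-\psi$ has a maximum greater than $\delta$. At a maximum point $w>\psi$, so the point lies in $B_2\cap\{w>0\}$. Near it, $A(w-A^{-1}E)=q-\ell$, so $w-A^{-1}E$ is $C^2$ there. Evaluating $A$ at the maximum gives $0\le q-\ell-A\psi$.

Therefore, if $\ell>1+\|A\psi\|_\infty$, then $w\le2\delta$ in $B_1$ and we take $W=0$. From now on $\ell$ is bounded, and we absorb it into $q$.

**Localization.** Take cutoffs $\chi\in C_c^\infty(B_4)$ and $\chi'\in C_c^\infty(B_5)$ with values in $[0,1]$, equal to $1$ on $B_3$ and $B_4$ respectively. Set
$$\Phi=-A^{-1}\big(\chi q+[A,\chi]w\big),\qquad \varphi=\chi'\Phi,\qquad W=V[\varphi]-\varphi.$$
The commutator term is bounded in $C^{1/2}$ and is $O(|x|^{-3})$ at infinity. Hence $\|\Phi\|_\infty+\|\varphi\|_{C^{3/2}}\le C$.

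The function $V_0=A^{-1}(\chi\nu)\ge0$ solves the obstacle problem with obstacle
$$\chi'V_0-\chi w=\varphi-\chi'A^{-1}(\chi E).$$
Indeed, it exceeds this obstacle by $(1-\chi')V_0+\chi w\ge0$, and $\chi\nu$ vanishes where this excess is positive. By (3.1),
$$|W-\chi w|\le C\|E\|_{L^3}\quad\text{in }B_4.$$

**Improving the obstacle.** Let $\alpha=\frac1{20}$. Mollify $\varphi$ at scale $t\le1$, and apply (3.1) and (3.2). The second differences of $V[\varphi]$ with step $y$ are then at most
$$Ct^{3/2}+Ct^{-1/2-\alpha}|y|^{3/2}.$$
Taking $t=|y|^{7/10}$ shows that $V[\varphi]$ and $W$ are bounded in $C^{1+\alpha}(\mathbb R^2)$.

In $B_2$ we have $AW=\nu'+q'$, where $\nu'=AV[\varphi]\ge0$ is bounded and $\nu'W=0$. The function
$$q'=q-A((1-\chi)w)+A((1-\chi')\Phi)$$
is bounded in $C^2(B_2)$.

Repeat the localization for $W$, now with no error term and with a cutoff in $C_c^\infty(B_2)$ equal to $1$ on $B_1$. This gives
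$$W=V[\varphi_1]-\varphi_1\quad\text{in }B_1,\qquad \|\varphi_1\|_{C^{2+\alpha}}\le C.$$

**The two inequalities.** By (3.2),
$$W(x)\le W(x)+W(-x)\le2W(0)+C|x|^{3/2},$$
which is (3.4). It suffices to prove (3.5) for small $s$. Put $R=s^{9/10}$.

Suppose first that $B_R$ meets $\partial\{W>0\}$. By (3.3), $W^{2/3}$ is within $CR^{7/6}=Cs^{21/20}$ of a convex function on $B_R$. Midpoint convexity between $0$ and $x\in B_s$ gives (3.5).

Suppose next that $W>0$ in $B_R$. Then $AV[\varphi_1]$ vanishes in $B_R$, and by (3.2) it is at most $C|x|^{1/2}$ everywhere. Differentiating the kernel of $A^{-1}$ twice gives $|D^2W|\le CR^{-1/2}$ in $B_{R/2}$. Hence $\omega(s)\le2W(0)+Cs^{31/20}$, which implies (3.5).

In the remaining case $W=0$ in $B_R$, and there is nothing to prove. ∎

## 4. Small solutions are almost scalar

In this section $u\in W^{1,8}(\mathbb R^2;\mathbb R^2)$ has compact support and solves (1.2) in $B_8$, with $g>0$ and $g(0)=1$. We assume
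$$|u(x)|\le\varepsilon\max\{1,|x|\}^{3/2}\ \text{ on }\mathbb R^2,\qquad
\|\nabla g\|_{L^8(B_8)}+\|\nabla h\|_{L^8(B_8)}\le\eta\le\varepsilon\le1. \tag{4.1}$$
Constants depend only on $\kappa$. For $R=5,6,7,8$, let $u^R$ be the product of $u$ with a fixed nonnegative cutoff in $C_c^\infty(B_R)$ that equals $1$ on $B_{R-1/4}$. Put $\tilde u=u^5$, and let $c$ be the mean of $f$ over $B_5$.

**Lemma 5.** *We have $\|\tilde u\|_{H^{3/2}}+\|f-c\|_{L^4(B_5)}\le C\varepsilon$. Moreover,*
$$L\tilde u+gf=c+q+h-h(0)\quad\text{in }B_4,\qquad \|q\|_{C^2(B_4)}\le C\varepsilon. \tag{4.2}$$

*Proof.* In $B_{R-1/2}$ we have
$$Lu^R+gf=h^R:=h-L(u-u^R).$$
The first and second derivatives of $L(u-u^R)$ are $O(\varepsilon)$ there, because $|y|^{-4}|y|^{3/2}$ is integrable at infinity. Thus $\|\nabla h^R\|_{L^8}\le C\varepsilon$. Testing against a fixed bump function then gives $|h^R|\le1+C\varepsilon$.

For a fixed cutoff $\chi$ and $w$ supported in $B_8$, we have
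$$\langle Lw,\chi^2w\rangle=\langle L(\chi w),\chi w\rangle+\tfrac12\langle[[L,\chi],\chi]w,w\rangle.$$
Consequently
$$\|\chi w\|_{H^{1/2}}^2\le C\langle Lw,\chi^2w\rangle+C\|w\|_{H^{-1/2}}^2. \tag{4.3}$$

First take $w=u^8$, with $\chi\in C_c^\infty(B_{15/2})$ equal to $1$ on $B_7$. Since $h^8\cdot u-g|u|\le C\varepsilon^2$, we obtain $\|u^7\|_{H^{1/2}}\le C\varepsilon$.

Next take $w=Du^7$, where $D$ is a difference quotient with small step, and take $\chi\in C_c^\infty(B_{13/2})$ equal to $1$ on $B_6$. The friction law gives $Df\cdot Du\ge0$, so $D(gf)\cdot Du\ge-|Dg||Du|$. Hence (4.3) gives
$$\|\chi Du\|_{H^{1/2}}^2\le C\varepsilon\|\chi Du\|_{L^2}+C\varepsilon^2.$$
It follows that $\|u^6\|_{H^{3/2}}+\|\tilde u\|_{H^{3/2}}\le C\varepsilon$.

In the plane $H^{3/2}\subset W^{1,4}\subset C^{1/2}$, so $\|Lu^6\|_{L^4}\le C\varepsilon$. The equation for $u^6$ now gives the bound on $f-c$.

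Finally, put $q=h(0)-c-L(u-\tilde u)$. Its derivatives were estimated above. Averaging (4.2) over $B_4$ shows that its mean is $O(\varepsilon)$. ∎

Choose a unit vector $e$ with $c=|c|e$. Wherever $u\ne0$ we have $|f|=1$, and therefore
$$|c-e|\le|f-c|,\qquad |f-e|\le2|f-c|. \tag{4.4}$$

**Lemma 6.** *Let $S(s)=\sup_{B_s}|u|$ and $\mathcal E=\varepsilon^{10/9}+\eta$. For $0<s\le1$,*
$$S(s)\le2|u(0)|+C(\varepsilon s^{3/2}+\mathcal E), \tag{4.5}$$
$$S(s/2)^{2/3}\le\tfrac12S(s)^{2/3}+2|u(0)|^{2/3}+C\big(\varepsilon^{2/3}s^{31/30}+\mathcal E^{2/3}\big). \tag{4.6}$$

*Proof.* Let $\Sigma=\{\tilde u\ne0\}$ and $\psi=\tilde u-|\tilde u|e$. By (4.4) and Lemma 5, $\|f-e\|_{L^4(\Sigma)}\le C\varepsilon$. Also $|f-e|\le2$.

The component
$$\psi\cdot e^\perp=\tilde u\cdot e^\perp=|\tilde u|(f-e)\cdot e^\perp$$
has $L^2$ norm $O(\varepsilon^2)$ and $H^{3/2}$ norm $O(\varepsilon)$. By interpolation, its norm in $H^{4/3}\subset W^{1,3}$ is $O(\varepsilon^{10/9})$.

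For the other component, $\partial_j(\psi\cdot e)=\mathbf 1_\Sigma(e-f)\cdot\partial_j\tilde u$. Hence
$$\|\nabla(\psi\cdot e)\|_{L^3}\le\|f-e\|_{L^{12}(\Sigma)}\|\nabla\tilde u\|_{L^4}\le C\varepsilon^{4/3}.$$
Together these bounds give $\|L\psi\|_{L^3}\le C\varepsilon^{10/9}$.

The $e$-component of (4.2) reads
$$A|\tilde u|=(1-e\cdot f)\mathbf 1_{\Sigma^c}-(1-|c|)+e\cdot q+E,$$
where
$$E=\tfrac12|f-e|^2\mathbf 1_\Sigma+e\cdot\big(h-h(0)-(g-1)f-L\psi\big).$$
The first term of $E$ has $L^3$ norm $O(\varepsilon^{4/3})$, so $\|E\|_{L^3(B_4)}\le C\mathcal E$.

Now apply Lemma 4 to $|\tilde u|/(C\varepsilon)$. Inequality (3.4) gives (4.5). Inequality (3.5) and the subadditivity of $t\mapsto t^{2/3}$ give (4.6). ∎

## 5. Proof of Theorem 2

Let $u\in\mathcal S(M)$ and $x_0\in B_{3/4}$. Write
$$S(s)=\sup_{B_s(x_0)}|u|,\qquad d=|u(x_0)|^{2/3},\qquad p=\tfrac32-10^{-4}.$$
For $r\le\frac1{32}$, the function
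$$u_r(x)=\frac{u(x_0+rx)}{r\,g(x_0)}$$
solves (1.2) in $B_8$, with data $g(x_0+r\,\cdot)/g(x_0)$ and $h(x_0+r\,\cdot)/g(x_0)$. The gradients of these data have $L^8$ norms at most $Cr^{3/4}$.

**Lemma 7 (optimal growth).** *There is $\varepsilon_0=\varepsilon_0(M,\kappa)>0$ with the following property. Suppose that $K\ge4$, $Kr_1^{p-1}\le\varepsilon_0$, and $S(s)\le Ks^p$ for all $s\ge r_1$. Then*
$$S(s)\le C_*s^{3/2}\quad\text{for all }s\ge d, \tag{5.1}$$
*where $C_*$ depends only on $M,\kappa,K,r_1$.*

*Proof.* Suppose that $S(s)\le Ks^p$ for all $s\ge r$. Then $u_r$ satisfies (4.1) with $\varepsilon=C_0Kr^{p-1}$ and $\eta=C_0r^{3/4}$, provided $r\le\frac1{32}$ and $\varepsilon\le1$. By (4.5), for $0<\vartheta<1$,
$$S(\vartheta r)\le2d^{3/2}+C_1Kr^p\big(\vartheta^{3/2}+\varepsilon^{1/9}+r^{1/4}\big).$$
Here $C_0$ and $C_1$ depend only on $M$ and $\kappa$.

Fix $\vartheta$ with $C_1\vartheta^{3/2}\le\vartheta^p/4$. Then choose $\varepsilon_0$ so small that, for all $r\le r_1/\vartheta$, the provisos hold and $C_1(\varepsilon^{1/9}+r^{1/4})\le\vartheta^p/4$. For $s=\vartheta r\ge d$ we obtain
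$$S(s)\le2s^{3/2}+\tfrac12Ks^p\le Ks^p.$$
By induction over the intervals $[\vartheta^{j+1}r_1,\vartheta^jr_1]$, the bound $S(s)\le Ks^p$ holds for all $s\ge d$.

To reach the exponent $\frac32$, let $d\le s\le r_1^{50/49}$ with $s>0$, and take $r=s^{49/50}$. Apply (4.6) to $u_r$ at radius $s/r$. With constants now depending on $K$,
$$S(s/2)^{2/3}\le\tfrac12S(s)^{2/3}+2d+Cr^{2p/3}(s/r)^{31/30}+C\big(r^{1+10(p-1)/9}+r^{7/4}\big)^{2/3}.$$
By the choice of $p$, the last two terms are at most $Cs^{1+1/2000}$. So $\Theta(s)=S(s)^{2/3}/s$ satisfies
$$\Theta(s/2)\le\Theta(s)+4d/s+Cs^{1/2000}.$$
The errors have a bounded sum over dyadic $s\ge d$. This proves (5.1) for $s\le r_1^{50/49}$. For larger $s$ it follows from the boundedness of $u$. ∎

Below the scale $d$ the solution does not vanish, but the nonlinearity $u/|u|$ has a very large derivative. The next lemma gives an estimate that is uniform in this regime.

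**Lemma 8.** *There are $d_*>0$ and $C$, depending only on $M,\kappa,C_*$, such that (5.1) and $d\le d_*$ imply*
$$|u(x_0+y)+u(x_0-y)-2u(x_0)|\le C|y|^{3/2}\quad\text{for all }y. \tag{5.2}$$

*Proof.* This is immediate if $d=0$. Otherwise $u_d$ satisfies (4.1) with $\eta=\varepsilon=Cd^{1/2}$. We use the notation of §4 for $u_d$ and its data.

Put $b=|u_d(0)|$, which is comparable to $\varepsilon$, and let $w=\tilde u/b$. Then
$$|w(0)|=1,\qquad \|w\|_{C^{1/2}}\le C,\qquad u(x_0+dx)=d^{3/2}w(x)\ \text{ in }B_4.$$
On a ball of fixed radius we have $|w|\ge\frac12$, and $f=w/|w|$ is bounded in $C^{1/2}$ there. By (4.4) and Lemma 5, $|c-e|\le C\varepsilon$. Averaging $f-e$ over $B_\varepsilon$ gives $|w(0)-e|\le C\varepsilon^{1/2}$. Equation (4.2) becomes
$$Lw+b^{-1}g(f-e)=H\quad\text{in }B_4,\qquad \|H\|_{C^{1/2}(B_4)}\le C.$$

For $\zeta$ near $e$ we can write
$$\zeta/|\zeta|-e=(\zeta\cdot e^\perp)N(\zeta),$$
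with $N$ smooth and $N(e)=e^\perp$. Let $\chi\in C_c^\infty(B_\delta)$ equal $1$ on $B_{\delta/2}$, where $\delta$ is small, and set $\phi=b^{-1}\chi\,w\cdot e^\perp$. Then on all of $\mathbb R^2$,
$$\big(L+b^{-1}e^\perp\otimes e^\perp\big)(\chi w)=Q:=\chi H+[L,\chi]w+\phi\,\big(e^\perp-gN(w)\big).$$

The matrix $\mathcal M(\xi)=(L(\xi)+b^{-1}e^\perp\otimes e^\perp)^{-1}$ has norm at most $2/|\xi|$. Differentiating the inverse gives $|\partial^j\mathcal M|\le C_j|\xi|^{-1-j}$, uniformly in $b$. Apply the Hölder multiplier theorem to $\xi_i\mathcal M$ and to $I-L\mathcal M$. This yields
$$[\nabla(\chi w)]_{1/2}+[\phi]_{1/2}\le C[Q]_{1/2}.$$

On $B_\delta$, the function $e^\perp-gN(w)$ has size at most $C(\delta^{1/2}+\varepsilon^{1/2})$ and has bounded $C^{1/2}$ seminorm. Also $\|\phi\|_\infty\le C\delta^{1/2}[\phi]_{1/2}$. Therefore
$$[Q]_{1/2}\le C_\delta+C(\delta^{1/2}+\varepsilon^{1/2})[\phi]_{1/2}.$$
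Since $[\phi]_{1/2}$ is finite, we can absorb the last term by fixing $\delta$ and $d_*$ small. Thus $\nabla w$ has bounded $C^{1/2}$ seminorm on $B_{\delta/2}$.

This proves (5.2) for $|y|<\delta d/2$. For larger $|y|$, the left side of (5.2) is at most $4S(\max\{|y|,d\})\le C|y|^{3/2}$. ∎

*Proof of Theorem 2.* The set $\mathcal S(M)$ is compact under uniform convergence. Indeed, along a subsequence $u,g,h$ converge uniformly and $f$ converges weakly-$*$, and (1.2) passes to the limit.

It therefore suffices to fix $u_*\in\mathcal S(M)$ and $x_*\in\overline B_{1/2}$, and to prove a uniform $C^{3/2}$ bound on some ball around $x_*$ for all $u\in\mathcal S(M)$ close to $u_*$.

If $u_*(x_*)\ne0$, then $f=u/|u|$ is uniformly bounded in $C^{3/4}$ near $x_*$. The bound follows from Schauder estimates for $L$.

If $u_*(x_*)=0$, we use Proposition 3 and the boundedness of $u_*$. They allow us to choose $r_1$ so small that $K=\varepsilon_0r_1^{1-p}\ge4$ and
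$$\sup_{B_{2s}(x_*)}|u_*|\le\tfrac12\varepsilon_0\,s\,(s/r_1)^{p-1}=\tfrac12Ks^p\qquad\text{for all }s\ge r_1.$$
Lemma 7 then applies, with the same $K$ and $r_1$, to all pairs $(u,x_0)$ close to $(u_*,x_*)$. After shrinking this neighborhood, we also have $d\le d_*$.

So (5.2) holds uniformly for such $u$, at all points $x_0$ of a fixed ball around $x_*$. The characterization of $C^{3/2}$ by second differences completes the proof. ∎

## 6. Proof of Theorem 1

Interior regularity is classical. Fix a point of $\Gamma$, and a bounded smooth domain $\Omega'\subset\Omega$ that coincides with $\Omega$ near that point and has $\overline{\Omega'}\subset\Omega\cup\Gamma$.

Up to a smooth term, $\sigma n=\mathcal N(U|_{\partial\Omega'})$, where $\mathcal N$ is the Dirichlet-to-traction operator. This is a classical pseudodifferential operator of order one, whose principal symbol is obtained from the half-space problem [H, Chapter XX]. In case (C), the flux condition and the additive constant in the pressure contribute only smooth terms.

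**The symbol.** Put $\vartheta=\frac{\lambda+\mu}{\lambda+3\mu}$ for the Lamé system, and $\vartheta=1$ for the Stokes system. Let $\zeta=(i\xi,-|\xi|)$ and $\hat\xi=\xi/|\xi|$. The decaying solution in $\{x_3>0\}$ with boundary value $be^{i\xi\cdot x'}$ is
$$U=e^{\zeta\cdot x}\Big(b+\vartheta x_3\frac{\zeta\cdot b}{|\xi|}\,\zeta\Big).$$
Writing $b=(b',b_3)$, its tangential traction has amplitude
$$\mu|\xi|\big(b'+\vartheta(\hat\xi\cdot b')\hat\xi-i(1-\vartheta)b_3\hat\xi\big).$$
For the Lamé system, its normal traction has amplitude
$$\mu|\xi|\big(i(1-\vartheta)\hat\xi\cdot b'+(1+\vartheta)b_3\big).$$

In cases (A) and (C), the normal component of $U$ is smooth near the chosen point, so it contributes a smooth term there. In case (B), we eliminate it using a parametrix of the elliptic normal–normal entry of $\mathcal N$.

In every case, with $f=-\sigma_T/g$, we find near the point that
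$$\mathcal PU_T+gf\in C^\infty.$$
Here $\mathcal P$ is classical of order one. In an orthonormal frame its principal symbol is $\mu L(\xi)$, with
$$\kappa=\frac{\lambda+\mu}{\lambda+3\mu}\ \text{ in (A)},\qquad
\kappa=\vartheta-\frac{(1-\vartheta)^2}{1+\vartheta}=\frac{\lambda}{\lambda+2\mu}\ \text{ in (B)},\qquad
\kappa=1\ \text{ in (C)}.$$
All three values lie in $[-\frac12,1]$, because $\mu>0$ and $3\lambda+2\mu>0$.

**Reduction to Theorem 2.** Since $gf$ is bounded, ellipticity gives $U_T\in W^{1,q}_{\rm loc}$ for all $q<\infty$. Choose isothermal coordinates on $\Gamma$, with metric $\omega^2|dx|^2$, and use the orthonormal frame $\omega^{-1}\partial_j$. In these coordinates $\mathcal P$ equals $\mu\omega^{-1}L$, locally up to an operator of order zero.

Let $u$ be $U_T$ multiplied by a cutoff that equals $1$ near the point. Near the point,
$$Lu+\frac{\omega g}{\mu}f=h,\qquad h\in W^{1,8},\qquad |f|\le1,\qquad f\cdot u=|u|.$$
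With a suitable choice of the cutoff and a dilation, $u\in\mathcal S(M)$ for some $M$. Theorem 2 shows that $U_T$ is $C^{1,1/2}$ near the point.

In case (B), $U\cdot n$ is an operator of order zero applied to $U_T$, plus a term that is smooth near the point. So in all three cases the full boundary value of $U$ is locally $C^{1,1/2}$. The boundary Schauder estimates for the Dirichlet problem for the Lamé and Stokes systems [ADN, GM] give $U\in C^{1,1/2}$ and $\sigma\in C^{0,1/2}$ up to $\Gamma$. ∎
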